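\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\bfY}{\mathbf{Y}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfB}{\mathbf{B}}
\newcommand{\bfK}{\mathbf{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}

\begin{document}

\title{\textbf{\Large Non-Bernoulli factors of Bernoulli shifts over all non-amenable groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over an amenable group, every free factor of a Bernoulli shift is Bernoulli. Popa showed that this fails for certain rigid groups, and Austin gave a geometric explanation for residually finite groups with property (T).

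We show that it fails for every countable non-amenable group. In particular it fails for non-abelian free groups, which answers a question of Bowen. Our example has arbitrarily small Rokhlin entropy, and it is not even a complemented factor of a Bernoulli shift. If the group is sofic, then no factor map from a Bernoulli shift onto it is model-surjective, relative to any sofic approximation.
\end{abstract}

\noindent MSC(2020): 37A35 (primary), 37A15, 37A50, 60G15, 94B25 (secondary)

\vspace{7pt}

\noindent Keywords: Bernoulli shift, factor of iid, complemented factor, model spaces, expander codes

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a countably infinite group. A \textbf{$G$-system} is a measure-preserving action of $G$ on a standard probability space. The \textbf{Bernoulli shift} with base $(K,\kappa)$ is the shift action on $(K^G,\kappa^{\times G})$, and a system is \textbf{Bernoulli} if it is isomorphic to one of these. A system $\bfY$ is a \textbf{complemented factor of a Bernoulli shift} if $\bfY\times\bfZ$ is Bernoulli for some system $\bfZ$. Allowing $\bfZ$ to be trivial, this class contains all Bernoulli systems.

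Ornstein proved that factors of Bernoulli shifts over $\bbZ$ are Bernoulli~\cite{Orn}, and Ornstein and Weiss extended this to essentially free factors over all amenable groups~\cite{OW}. The first counterexamples for other groups came from the cohomology calculations of Popa and Sasyk~\cite{PoSa} and Popa~\cite{Pop06}. If $G$ has property (T), for instance, then the quotient $\bbT^G/\bbT$ by the constant configurations is not Bernoulli. This \textbf{Popa factor} works whenever the Bernoulli shifts of $G$ are cocycle superrigid, which is now known for products of infinite groups that are not both amenable~\cite{Pop08}, for $L^2$-rigid groups~\cite{PeSi}, and for inner amenable non-amenable groups~\cite{TD}. This method cannot reach all non-amenable groups. Cocycle superrigidity fails if the first $\ell^2$-Betti number is positive~\cite{PeSi}, and over treeable groups the Popa factor is Bernoulli~\cite{GS}. Bowen asks in~\cite[Subsection 7.1.1]{Bow20} whether a Bernoulli shift over a free group can have any non-Bernoulli factor.

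Austin~\cite{Aus} studied the Popa factor through its spaces of good models over a sofic approximation $\Sigma$. His Theorem D shows that, if $G$ is an infinite residually finite group with property (T), then these spaces are asymptotically disconnected for a suitable $\Sigma$. Those of a Bernoulli shift are connected, and connectedness is inherited through the factor maps that he calls `model-surjective'. So no factor map from a Bernoulli shift to the Popa factor is model-surjective rel this $\Sigma$. He deduces that the Popa factor is not a complemented factor of a Bernoulli shift~\cite[Corollary D$''$]{Aus}.

With a different example, we obtain both of these conclusions under no hypothesis besides non-amenability (and soficity, where it is needed for the statement).

\vspace{7pt}

\noindent\textbf{Theorem A}\quad \emph{Let $G$ be any countable non-amenable group and let $\delta>0$. There is an essentially free $G$-system $\bfY$ such that}
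\begin{itemize}
\item[(i)] \emph{$\bfY$ is a factor of every nontrivial Bernoulli shift over $G$;}
\item[(ii)] \emph{$\bfY$ has a countable generating partition of Shannon entropy less than $\delta$;}
\item[(iii)] \emph{$\bfY\times\bfZ$ is not Bernoulli for any $G$-system $\bfZ$. In particular, $\bfY$ is not Bernoulli.}
\end{itemize}

Together with~\cite{OW}, this determines the exact range of Ornstein's factor theorem.

\vspace{7pt}

\noindent\textbf{Corollary A$'$}\quad \emph{A countably infinite group is amenable if and only if every essentially free factor of each of its Bernoulli shifts is Bernoulli.} \qed

\vspace{7pt}

The statement about model spaces holds for all sofic approximations at once.

\vspace{7pt}

\noindent\textbf{Theorem B}\quad \emph{If $G$ is also sofic, then the system $\bfY$ constructed for Theorem A has the following property. For every sofic approximation $\Sigma$, no factor map from a Bernoulli shift to $\bfY$ is model-surjective rel $\Sigma$.}

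\vspace{7pt}

The entropy bound in Theorem A yields examples on two symbols, and continuum many examples for each sofic group.

\vspace{7pt}

\noindent\textbf{Corollary A$''$}\quad \emph{Let $G$ be countable and non-amenable. Among the essentially free factors of Bernoulli shifts which are not complemented factors of Bernoulli shifts, there are}
\begin{itemize}
\item[(i)] \emph{invariant measures on $\{0,1\}^G$ with any prescribed nontrivial one-site marginal;}
\item[(ii)] \emph{systems with any prescribed sofic entropy in $(0,\infty)$, relative to any given sofic approximation of $G$.}
\end{itemize}

Our system consists of a sequence of random graphs on sparser and sparser subsets of $G$, with edges labeled by elements of finite fields. The symbols on the $n$th graph are fed into an error-correcting code, whose output prescribes some of the symbols on the $(n-1)$th graph. If the graphs are expanders, then a small change at one level forces a larger change at the level below. We show that this is incompatible with the Ornstein--Uhlenbeck deformation of a Bernoulli shift. On the other hand, each graph can also be generated along with a hidden height function which increases along almost all its edges. This leaves the law of the graph exactly unchanged, but it destroys the expansion and allows almost all the equations to be solved one height at a time. That is how $\bfY$ is obtained as a factor. The heights are then forgotten, and the graphs are expanders again from the point of view of $\bfY$ itself.

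Several of these ingredients have precedents. The heights are hidden by the Ornstein--Weiss observation that increments of uniform variables along a tree are independent~\cite{OW}. The codes and the count in Lemma~\ref{lem:barrier} follow Tanner~\cite{Tan} and Sipser and Spielman~\cite{SiSp}. Solving equations layer by layer is the principle of spatially coupled codes~\cite{FZ,KRU}, and a planted failure of expansion is used as a cryptographic trapdoor in~\cite{ABW}. Deformations of Bernoulli shifts are central to Popa's work and to~\cite[Theorem C]{Aus}, and driving such a path into a forbidden distance is the overlap-gap method of Gamarnik and Sudan~\cite{GaSu}. Forbidden distances between models also underlie the counterexamples to the weak Pinsker property in~\cite{Bow22,ABS}. Those papers do not construct factors of Bernoulli shifts, and the parity-check system in~\cite{ABS} is not even weakly contained in one.

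We do not claim that $\bfY$ has disconnected model spaces. Disconnectedness cannot hold for every sofic approximation, as Theorem B does: if the $n$th approximation is replaced by $n$ disjoint copies of itself, then two good models of an ergodic system can be joined by switching one copy at a time. But the following remains open, as does the question in~\cite{Aus} of whether complemented factors of Bernoulli shifts are Bernoulli.

\begin{ques}
Does every non-amenable sofic group have a factor of a Bernoulli shift whose model spaces are disconnected relative to some sofic approximation? Does every non-amenable group have an essentially free factor of a Bernoulli shift which is not an inverse limit of Bernoulli shifts?
\end{ques}

\section{Random graphs over a non-amenable group}

\subsection{Processes and a spectral estimate}

From now on $G$ is countable and non-amenable, with identity $e$. It acts on $K^G$ by the right shift $(S^gx)_h=x_{hg}$. We write $\bfB$ for the Bernoulli shift over $[0,1]$ with Lebesgue measure. Every Bernoulli shift is a factor of $\bfB$, and $\bfB\times\bfB\cong\bfB$.

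A \textbf{process} on a system $(X,\mu,T)$ is a family $(f_g)_{g\in G}$ of measurable functions with $f_g=f_e\circ T^g$. An \textbf{invariant random set} is a random $U\subseteq G$ whose indicator is a process, and its \textbf{density} is $\P(e\in U)$. Similarly, the density of an invariant random subset of $G\times\{1,\dots,k\}$ is the expected number of its members with first coordinate $e$. A random function $\varphi$ on $G\times G$ is \textbf{equivariant} if $\varphi(g,h)\circ T^a=\varphi(ga,ha)$. If it is also non-negative, it satisfies the mass-transport identity
\[\E\sum_h\varphi(e,h)=\E\sum_h\varphi(h,e).\]
This identity justifies all our double-counting with densities.

The following is a relative form of the familiar fact that Bernoulli shifts have tempered Koopman representations.

\begin{lem}\label{lem:spectral}
Let $a$ and $b$ be independent iid processes. Let $M(g,h)\geq0$ be a symmetric equivariant kernel which depends only on $a$ and almost surely has norm at most $c$ on $\ell^2(G)$. If $f$ is a bounded real process depending on $(a,b)$ and $\E[f_e\,|\,a]=0$, then
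\[\Big|\E\sum_gM(e,g)f_ef_g\Big|\leq c\,\E f_e^2.\]
\end{lem}

\begin{proof}
With $a$ fixed, take the orthogonal (Hoeffding) decomposition $f_g=\sum_Ff_{g,F}$ in the variables $b$. Here $F$ runs over the nonempty finite subsets of $G$, and $f_{g,F}$ depends only on $b|_F$ and has mean zero in each of those variables. Define $\varphi\geq0$ by
\[\varphi(g,h)^2:=\sum_{F\ni h}|F|^{-1}\,\E[f_{g,F}^2\,|\,a].\]
This is equivariant, and $\sum_h\varphi(g,h)^2=\E[f_g^2\,|\,a]$. Orthogonality and Cauchy--Schwarz give $|\E[f_ef_g\,|\,a]|\leq\sum_h\varphi(e,h)\varphi(g,h)$. By two uses of mass transport, the quantity to be bounded is at most
\begin{multline*}
\E\sum_{h,g}M(e,g)\varphi(e,h)\varphi(g,h)=\E\sum_{g',g}M(g',g)\varphi(g',e)\varphi(g,e)\\
\leq c\,\E\sum_g\varphi(g,e)^2=c\,\E f_e^2.\qedhere
\end{multline*}
\end{proof}

\subsection{The graphs}\label{subs:graphs}

Fix the absolute constants
\[w:=2^{-21},\qquad \eps:=w/8,\qquad k:=r^2,\qquad m:=k/2,\]
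where $r$ is an even integer so large that $8r^{-1/4}\leq\eps/2$. For $n\geq0$ put
\[t_n:=4^{-n},\qquad L_n:=2^{n^2},\qquad R_n:=2^{n^3},\qquad \rho_n:=2^{-n^4}.\]

By Kesten's theorem~\cite{Kes}, there is a finitely supported symmetric probability measure on $G$ whose convolution operator on $\ell^2(G)$ has norm less than $1$. Let $\eta_n$ be its first convolution power with norm at most $\rho_n$, and let $D_n$ be the support of $\eta_n$. Then $\log|D_n|=O(n^4)$ and $\sum_s\eta_n(s)^2\leq\rho_n^2$. If $f$ is a $[0,1]$-valued process on a Bernoulli shift, Lemma~\ref{lem:spectral} applied to $f-\E f_e$ gives
\begin{equation}\label{eq:mixing}
\sum_s\eta_n(s)\,\E f_ef_s\leq(\E f_e)^2+\rho_n.
\end{equation}

Choose $n_0$ so large that the following hold for every $n\geq n_0$:
\begin{align}
m+2k(2|D_n|+1)&\leq2^{2^n},\label{eq:c1}\\
4kR_n\rho_n/t_n&\leq1/R_n,\label{eq:c2}\\
k\exp(-R_n/L_n)+1/R_n&\leq1/L_n,\label{eq:c3}\\
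3\rho_n/t_n^2+\rho_n/t_n+1/R_n&\leq\eps t_n/2.\label{eq:c4}
\end{align}
Any larger value of $n_0$ will do equally well. The \textbf{levels} of our construction are the integers $n\geq n_0$. While working at a single level we often omit the subscript $n$.

Let $(\ell_g)_{g\in G}$ be iid non-negative integers with $\P(\ell_g\geq n)=t_n$, and let $V_n:=\{g:\ \ell_g\geq n\}$. Define
\[\theta_n(g):=\sum_s\eta_n(s)1_{V_n}(sg),\qquad Q_n(g,h):=\frac{\eta_n(hg^{-1})\,1_{V_n}(g)\,1_{V_n}(h)}{\max\{t_n,\theta_n(g),\theta_n(h)\}}.\]
The kernel $Q_n$ is symmetric, its row and column sums are at most $1$, and
\begin{equation}\label{eq:Q}
Q_n(g,sg)\leq\eta_n(s)/t_n.
\end{equation}

A \textbf{slot} at level $n$ is a pair $(g,j)$ with $g\in V_n$ and $1\leq j\leq k$. Given $\ell$, each slot at each level independently receives a \textbf{pointer} $p_n(g,j)\in D_n\cup\{\ast\}$. It equals $s\in D_n$ with probability $Q_n(g,sg)$, and equals $\ast$ with the remaining probability. In the first case we regard the slot as a directed edge with tail $g$ and head $sg\in V_n$. In the second case the slot is \textbf{dangling}, and has a tail but no head. Notice that the head of $(e,j)$, if there is one, is $p_n(e,j)$ itself.

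The obvious way to generate the pointers is to take iid uniform variables $\xi_n(g,j)\in[0,1]$, independent of $\ell$, and to let $p_n(g,j)$ be a fixed function of $\xi_n(g,j)$ and the probabilities $(Q_n(g,sg))_{s\in D_n}$. We call this the \textbf{standard sampling}. A different way appears in Lemma~\ref{lem:plant}.

\begin{lem}\label{lem:dangling}
For each $j$ we have $\P(e\in V_n,\ p_n(e,j)=\ast)\leq3\rho_n/t_n^2$.
\end{lem}

\begin{proof}
The variable $\theta(g)$ has mean $t$ and variance at most $\rho^2$, so $\E|\theta(g)-t|\leq\rho$. Also
\[\frac{1}{\max\{t,\theta(e),\theta(s)\}}\geq\frac1t-\frac{|\theta(e)-t|+|\theta(s)-t|}{t^2}.\]
Hence, when $e\in V$,
\[1-\sum_sQ(e,s)\leq\frac{|\theta(e)-t|}{t}+\frac{1}{t^2}\Big(|\theta(e)-t|+\sum_s\eta(s)|\theta(s)-t|\Big).\]
The right-hand side has expectation at most $3\rho/t^2$.
\end{proof}

Cycles will always be understood in the underlying undirected multigraph, so loops and pairs of parallel edges count as cycles.

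\begin{lem}\label{lem:cycles}
Suppose that, given $\ell$, each $g\in V_n$ has $N\leq kR_n$ independent pointers with the law above. Then $e$ lies on a cycle of the resulting graph with probability at most $1/R_n$.
\end{lem}

\begin{proof}
A cycle of length $a$ through $e$ is specified by vertices $e=g_0,g_1,\dots,g_a=e$, together with a direction and a pointer index for each step. Its edges come from distinct pointers. By~\eqref{eq:Q} and the symmetry of $\eta$, it is present with conditional probability at most $\prod_i\eta(g_ig_{i-1}^{-1})/t$. The expected number of such cycles is therefore at most $(2N/t)^a\eta^{\ast a}(e)\leq(2N\rho/t)^a$. Sum over $a\geq1$ and use~\eqref{eq:c2}.
\end{proof}

\subsection{Expansion}

Given an invariant random set $U\subseteq V_n$, let
\[q_n(U):=\frac1k\sum_{j=1}^k\P\big(e\in U,\ p_n(e,j)\in U\cup\{\ast\}\big).\]
Thus $kq_n(U)$ is the density of slots which start in $U$ and fail to leave it. We need to bound this even for sets $U$ which depend on the pointers.

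\begin{prop}\label{prop:expansion}
Consider the Bernoulli shift generated by $\ell$, the variables $\xi_n$, and any further independent iid labels, with $p_n$ given by the standard sampling. Every invariant random set $U\subseteq V_n$ on this system, of density $\tau t_n$, satisfies
\begin{equation}\label{eq:expanding}
q_n(U)\leq(\tau^2+\eps)t_n.
\end{equation}
\end{prop}

\begin{proof}
Let $f$ be the indicator of $U$. Write $p_j:=p_n(e,j)$, put $p_j:=\ast$ if $e\notin V$, and give every real process the value $0$ at $\ast$.

Split $\{1,\dots,k\}$ into blocks $J_1,\dots,J_r$ of size $r$. Let $\mathcal{A}_i$ be the $\s$-algebra generated by $\ell$ and all $\xi_n(g,j)$ with $j\in J_i$. Define processes
\[f^0:=\E[f\,|\,\ell],\qquad f^i:=\E[f\,|\,\mathcal{A}_i]-f^0,\qquad h^i:=f-f^0-f^i.\]
They all vanish off $V$. The spaces $L^2(\mathcal{A}_i)\ominus L^2(\ell)$ are mutually orthogonal, so
\begin{equation}\label{eq:Bessel}
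\sum_{i=1}^r\|f^i_e\|_2^2\leq t.
\end{equation}
Also $|h^i|\leq1$ and $\|h^i_e\|_2^2\leq t$. If $j\in J_i$ then $p_j$ is $\mathcal{A}_i$-measurable. Since $f^0$ and $f^0+f^i$ take values in $[0,1]$, it follows that
\begin{align*}
\E f_ef_{p_j}&=\E(f^0_e+f^i_e)(f^0_{p_j}+f^i_{p_j})+\E h^i_eh^i_{p_j}\\
&\leq\E f^0_ef^0_{p_j}+\big(\E|f^i_e|+\E|f^i_{p_j}|\big)+\E h^i_eh^i_{p_j}.
\end{align*}
We estimate these three terms in turn.

\vspace{7pt}

\emph{Step 1.}\quad By~\eqref{eq:Q} and~\eqref{eq:mixing},
\[\E f^0_ef^0_{p_j}\leq\frac1t\sum_s\eta(s)\,\E f^0_ef^0_s\leq\tau^2t+\rho/t.\]

\emph{Step 2.}\quad Let $N_j$ be the number of $g$ for which $(g,j)$ has head $e$. It vanishes unless $e\in V$. Given $\ell$, it is a sum of independent indicators with total mean at most $1$. So $\E N_j^2\leq2t$, and mass transport gives
\[\E|f^i_e|+\E|f^i_{p_j}|=\E\big[|f^i_e|(1_V(e)+N_j)\big]\leq3\sqrt t\,\|f^i_e\|_2.\]
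By~\eqref{eq:Bessel}, the average of this over $i$ is at most $3r^{-1/2}t$.

\vspace{7pt}

\emph{Step 3.}\quad Fix $i$ and consider the graph formed by the slots with $j\in J_i$. The in-degree $N:=\sum_{j\in J_i}N_j$ of $e$ satisfies $\E N^2\leq2r^2t$, as in Step 2. Delete every edge whose head has in-degree greater than $r^{3/2}$, and every edge which lies on a cycle. By Lemma~\ref{lem:cycles}, the deleted edges have density at most
\[r^{-3/2}\,\E N^2+r/R\leq2r^{1/2}t+r/R.\]
The remaining graph is an $\mathcal{A}_i$-measurable forest with degrees at most $2r^{3/2}$. Its adjacency operator therefore has norm at most $2(2r^{3/2})^{1/2}\leq3r^{3/4}$. Applying Lemma~\ref{lem:spectral} to this operator and to $h^i$, we obtain
\[\frac1r\sum_{j\in J_i}\E h^i_eh^i_{p_j}\leq3r^{-1/4}t+2r^{-1/2}t+1/R.\]

Adding the three estimates and the bound from Lemma~\ref{lem:dangling} gives
\[q_n(U)\leq\tau^2t+8r^{-1/4}t+3\rho/t^2+\rho/t+1/R.\]
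The choice of $r$ and~\eqref{eq:c4} complete the proof.
\end{proof}

\section{A tower of codes}

\subsection{The equations}

Let $\F_n$ be the field with $2^{2^n}$ elements. Each slot at level $n$ will carry a \textbf{symbol} $u_n(g,j)\in\F_n$ in addition to its pointer. We record this information in the compact alphabet
\[\Y:=\prod_{n\geq n_0}\Big(\big((D_n\cup\{\ast\})\times\F_n\big)^k\cup\{\bot\}\Big).\]
For $y\in\Y^G$, the entry $y_{n,g}$ lists the pointers and symbols of the level-$n$ slots at $g$, and equals $\bot$ if $g\notin V_n$.

A slot $(g,j)$ with pointer $s$ has a \textbf{half-edge} at $g$ with label $(\mathrm{out},j,s)$. If $s\neq\ast$, it also has a half-edge at $sg$ with label $(\mathrm{in},j,s)$. Let $\Lambda_n$ be the set of the $k(2|D_n|+1)$ possible labels. For each $v\in G$ and $\lambda\in\Lambda_n$, only one slot could have a half-edge at $v$ with label $\lambda$. Let $z_v(\lambda)$ be the symbol of that slot if this half-edge is present, and let $z_v(\lambda):=\bot$ otherwise.

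Using~\eqref{eq:c1}, choose distinct elements $\alpha_1,\dots,\alpha_m$ and $\beta_\lambda,\beta'_\lambda$ ($\lambda\in\Lambda_n$) of $\F_n$. The \textbf{check} at $v\in V_n$ is the vector $C_n(v)\in\F_n^m$ of values at $\alpha_1,\dots,\alpha_m$ of the rational function
\begin{equation}\label{eq:check}
\sum_{\lambda:\ z_v(\lambda)\neq\bot}\Big(\frac{z_v(\lambda)}{X-\beta_\lambda}+\frac{1}{X-\beta'_\lambda}\Big).
\end{equation}
The second summand makes the check sensitive to the graph as well as to the symbols.

\begin{lem}\label{lem:Cauchy}
The checks have the following properties.
\begin{enumerate}
\item If $z_v$ and $z'_v$ differ at between $1$ and $m/4$ labels, then the corresponding checks differ in at least $m/2$ coordinates.
\item If there is no loop at $v$, and all pointers and all other symbols are fixed, then $C_n(v)$ is a bijective function of $(u_n(v,1),\dots,u_n(v,m))$.
\end{enumerate}
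\end{lem}

\begin{proof}
A sum of $a\geq1$ nonzero terms $c/(X-\beta)$ with distinct poles has a nonzero numerator of degree less than $a$, so it vanishes at fewer than $a$ of the points $\alpha_i$. In part 1, the difference of the two functions~\eqref{eq:check} is such a sum with $1\leq a\leq m/2$. The same observation with $a\leq m$ shows that the map in part 2 is injective, and hence bijective.
\end{proof}

Fix a bijection $\F_n\to\F_{n-1}^2$. Applied in each coordinate, it gives a bijection $\iota_n:\F_n^m\to\F_{n-1}^k$. Our configurations will satisfy the equations
\begin{equation}\label{eq:tower}
\big(u_{n-1}(v,j)\big)_{j=1}^k=\iota_n\big(C_n(v)\big)\qquad\hbox{for all $n>n_0$ and $v\in V_n$}.
\end{equation}

For $N\geq n_0$, define an invariant measure $\nu_N$ on $\Y^G$ as follows. Choose $\ell$ and the pointers at levels $n_0,\dots,N$ as in Subsection~\ref{subs:graphs}. Call a symbol \textbf{free} if it is at level $N$, or if it is at a level $n<N$ and its tail lies in $V_n\setminus V_{n+1}$. Given $\ell$ and the pointers, choose the free symbols independently and uniformly. Determine the other symbols from~\eqref{eq:tower} for $n=N,N-1,\dots,n_0+1$ in turn. Finally, put $\bot$ at all levels above $N$.

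If the standard sampling is used, this presents $\nu_N$ as the image of an iid process under a map in which each output site depends on finitely many input sites.

\begin{prop}\label{prop:factor}
The measures $\nu_N$ converge weak$^\ast$ to a measure $\nu$, and the system $\bfY:=(\Y^G,\nu,S)$ is a factor of $\bfB$.
\end{prop}

Each equation in~\eqref{eq:tower} involves finitely many entries $y_{n,g}$, so they all hold $\nu$-almost surely. Likewise, under $\nu$ the sets $V_n$ and the pointers have the joint law given in Subsection~\ref{subs:graphs}.

\subsection{Hidden heights and the proof of Proposition~\ref{prop:factor}}

Suppose that each $v\in V_n$ is given a \textbf{height} $\omega_v\in\{0,\dots,L_n-1\}$. Call $v$ \textbf{regular} if $\omega_v<L_n-1$ and every non-dangling slot with tail $v$ has its head at height $\omega_v+1$. Otherwise call $v$ a \textbf{sink}.

\begin{lem}\label{lem:plant}
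From $\ell$ and an independent iid process one can equivariantly construct level-$n$ pointers and heights so that the pointers have the same conditional law given $\ell$ as in Subsection~\ref{subs:graphs}, and the sinks have density at most $2/L_n$.
\end{lem}

\begin{proof}
Given $\ell$, choose for each slot a list of $R$ independent \textbf{candidate} pointers with the required law. Independently, choose iid uniform heights.

Now mark some of the candidates. If a candidate is an edge from $g$ to $h$ which lies on no cycle of the graph of all candidates, mark it if and only if
\[\omega_h-\omega_g\equiv1\pmod L.\]
Mark every other candidate, including the dangling ones, by an independent coin with success probability $1/L$.

Condition on $\ell$ and the candidates. The edges on no cycle form a forest. The increments of iid uniform elements of $\bbZ/L\bbZ$ along the edges of a forest are iid and uniform, as one sees by removing leaves from any finite subforest. So the marks are iid with success probability $1/L$, and this conditional law does not depend on $\ell$ or the candidates.

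Let the pointer of each slot be its first marked candidate, or its first candidate if none is marked. The index selected depends only on the marks, so the pointers have the required conditional law.

If $e$ is a sink, then either $\omega_e=L-1$, or some slot at $e$ has no marked candidate, or $e$ lies on a cycle of candidates. By Lemma~\ref{lem:cycles} and~\eqref{eq:c3}, this has probability at most
\[1/L+k\exp(-R/L)+1/R\leq2/L.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:factor}]
Apply Lemma~\ref{lem:plant} at every level, using the same $\ell$ but otherwise independent labels. Let $\mathcal{D}$ be the $\s$-algebra generated by $\ell$ and all the pointers and heights. Using further independent labels, we construct processes $y^{(N)}$, $N\geq n_0$, on a single copy of $\bfB$. Each $y^{(N)}$ will have these pointers and will satisfy~\eqref{eq:tower} up to level $N$, and its free symbols will be independent and uniform given $\mathcal{D}$. Hence it will have law $\nu_N$. For $N=n_0$ we simply choose all the symbols at random.

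\vspace{7pt}

\emph{Step 1.}\quad Suppose that $y^{(N-1)}$ has been constructed. For $v\in V_N$, let $b_v\in\F_N^m$ be the vector such that $\iota_N(b_v)$ is the list of level-$(N-1)$ symbols of $y^{(N-1)}$ at $v$. Those symbols are free. So, given $\mathcal{D}$, the vectors $b_v$ are iid uniform and independent of the remaining free symbols of $y^{(N-1)}$. Keep those remaining symbols as the free symbols of $y^{(N)}$ below level $N$.

At level $N$, assign fresh uniform symbols to all slots whose tail is a sink, and to all slots $(v,j)$ with $j>m$. Then treat the regular vertices in order of increasing height. If $v$ is regular, there is no loop at $v$, and each edge into $v$ comes either from a sink or from a regular vertex of smaller height. Thus the only symbols in $C_N(v)$ not yet assigned are $u_N(v,1),\dots,u_N(v,m)$. By part 2 of Lemma~\ref{lem:Cauchy}, there is a unique choice of them for which $C_N(v)=b_v$. Make this choice. The procedure ends after $L_N-1$ rounds.

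Condition on $\mathcal{D}$, the retained symbols, the fresh symbols, and the outcomes of the earlier rounds. In the current round, the tuple assigned at $v$ is then a bijective function of $b_v$, and these vectors $b_v$ have not been used before. So the tuples are independent and uniform. It follows that all the free symbols of $y^{(N)}$ are independent and uniform given $\mathcal{D}$. Define its other symbols by~\eqref{eq:tower}.

\vspace{7pt}

\emph{Step 2.}\quad At level $N-1$, the processes $y^{(N)}$ and $y^{(N-1)}$ can differ only at the sinks of level $N$. If $n_0<n<N$ and they differ at level $n$ on a set of vertices of density $a$, then at level $n-1$ they can differ only at those vertices and at the heads of their slots. These have density at most $(k+1)a$. Therefore
\[\P\big(y^{(N)}_{n,e}\neq y^{(N-1)}_{n,e}\big)\leq2(k+1)^N2^{-N^2}\qquad\hbox{for}\ n_0\leq n<N.\]
This is summable in $N$. By the Borel--Cantelli lemma, every entry $y^{(N)}_{n,g}$ is almost surely eventually constant. The limit is a $\Y$-valued process on $\bfB$, and its law is the weak$^\ast$ limit of the $\nu_N$.
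\end{proof}

\section{Expanding realizations and Theorem A}

A \textbf{realization} of $\bfY$ on a system is a $\Y$-valued process on that system with law $\nu$. Equivalently, it is a factor map to $\bfY$.

\begin{dfn}[Expanding realizations]
A realization of $\bfY$ on a system $\mathbf{X}$ is \textbf{expanding} if~\eqref{eq:expanding} holds for every $n>n_0$ and every invariant random set $U\subseteq V_n$ defined on $\mathbf{X}$, where $\tau t_n$ is the density of $U$.
\end{dfn}

This depends on the ambient system, and not only on the law $\nu$. In the realization constructed above, the vertices whose heights lie in a suitable interval violate~\eqref{eq:expanding}. The next proposition shows that such sets cannot be recovered from $\bfY$, even with extra randomness.

\begin{prop}\label{prop:own}
The first-coordinate realization of $\bfY$ on $\bfY\times\bfB$ is expanding.
\end{prop}

\begin{proof}
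Fix $n$. First suppose that the event $\{e\in U\}$ is determined by finitely many entries $y_{n',g}$ and finitely many binary digits of the coordinates of $\bfB$. The same rule defines a set $U\subseteq V_n$ when $\nu$ is replaced by $\nu_N$ with $N\geq n$. Generate $\nu_N$ by the standard sampling. Then Proposition~\ref{prop:expansion} gives~\eqref{eq:expanding} for that set. Both sides of~\eqref{eq:expanding} are determined by finitely many entries, so it persists as $N\to\infty$.

A general $U\subseteq V_n$ can be approximated in density by sets $U'\subseteq V_n$ of this kind. Since
\[|q_n(U)-q_n(U')|\leq(1+|D_n|)\,\P(e\in U\triangle U'),\]
the inequality holds for $U$ too.
\end{proof}

\subsection{A forbidden distance}

Let $y$ and $y'$ be two realizations on the same system. We use primes for objects associated to $y'$. A pair $(g,j)$ is a \textbf{changed slot} at level $n$ if it is a slot in exactly one of $y$ and $y'$, or if it is a slot in both and its pointer or symbol differs. Let
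\[d_n(y,y'):=\frac{\hbox{density of the changed slots at level $n$}}{kt_n}.\]

\begin{lem}\label{lem:barrier}
If $y$ is expanding, $n>n_0$ and $d_n(y,y')=w$, then $d_{n-1}(y,y')\geq2w$.
\end{lem}

\begin{proof}
Let $c(v)$ be the number of labels $\lambda\in\Lambda_n$ with $z_v(\lambda)\neq z'_v(\lambda)$. Every such discrepancy comes from a changed slot, and each changed slot produces at most four. So $\E\,c(e)\leq4kwt$. Put
\[H:=\{v\in V:\ c(v)\geq m/64\},\qquad I:=\{v\in V:\ 1\leq c(v)<m/64\}.\]
Markov's inequality shows that $H$ has density at most $2^9wt$. A vertex in $V\setminus V'$ has $c(v)\geq k$, so $I\subseteq V\cap V'$.

The sets $V\setminus V'$ and $V'\setminus V$ have the same density, and every slot with its tail in either of them is changed. Hence the changed slots which are slots of $y$ have density at least $kwt/2$. Since $y$ is expanding, the slots of $y$ with all their half-edges in $H$ have density
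\[kq_n(H)\leq k(2^{18}w^2+\eps)t=kwt/4.\]
Therefore the changed slots of $y$ with a half-edge in $V\setminus H$ have density at least $kwt/4$.

If a slot of $y$ is changed, then each of its half-edges in $y$ is a discrepancy. So each of the half-edges just found is at a vertex of $I$, and each vertex of $I$ has fewer than $m/64$ of them. Consequently
\[\P(e\in I)\geq\frac{64}{m}\cdot\frac{kwt}{4}=32wt.\]

For $v\in I$, part 1 of Lemma~\ref{lem:Cauchy} shows that $C_n(v)$ and $C'_n(v)$ differ in at least $m/2$ coordinates. By~\eqref{eq:tower}, at least $m/2$ slots with tail $v$ are changed at level $n-1$. Since $k=2m$ and $t_{n-1}=4t$, we conclude that
\[d_{n-1}(y,y')\geq\frac{(m/2)\cdot32wt}{2m\cdot4t}=2w.\qedhere\]
\end{proof}

\subsection{Realizations on Bernoulli shifts}

We use Nelson's hypercontractive inequality~\cite{Nel} in the following form. Let $\zeta$ and $\zeta'$ be independent families of iid standard Gaussians indexed by $G$, and for $a\geq0$ let
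\[\zeta^a:=\exp(-a)\,\zeta+\sqrt{1-\exp(-2a)}\,\zeta'.\]
Then every Borel set $A\subseteq\bbR^G$ satisfies
\begin{equation}\label{eq:Nelson}
\P(\zeta\in A,\ \zeta^a\in A)\leq\P(\zeta\in A)^{2/(1+\exp(-a))}.
\end{equation}
Indeed, the left-hand side is $\|P_{a/2}1_A\|_2^2$, where $(P_a)_{a\geq0}$ is the Ornstein--Uhlenbeck semigroup, and $P_{a/2}$ is a contraction from $L^{1+\exp(-a)}$ to $L^2$.

\begin{prop}\label{prop:rigid}
If $y$ is a realization of $\bfY$ on a Bernoulli shift $\bfK$, then $y$ is not expanding when regarded as a realization on $\bfK\times\bfB$.
\end{prop}

\begin{proof}
Write $\bfK\times\bfB$ as $(\bfK\times\bfB)\times\bfB$. Both of these factors have non-atomic standard bases, so we may identify them with Gaussian families $\zeta$ and $\zeta'$ as above. Then $y=\pi(\zeta)$ for some factor map $\pi$. Each $\zeta^a$ has the same law as $\zeta$, so $y^a:=\pi(\zeta^a)$ is another realization of $\bfY$ on the same system.

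For any Borel set $A$, the map $a\mapsto1_A(\zeta^a)$ is continuous in $L^1$. To see this, approximate $1_A$ in $L^1$ by a bounded continuous function; the error does not depend on $a$. Hence each function
\[d_n(a):=d_n(y,y^a)\]
is continuous, and $d_n(0)=0$. Choose $a_0>0$ so that $d_{n_0}<w$ on $[0,a_0]$.

Suppose that $y$ is expanding. If $d_{n-1}<w$ on $[0,a_0]$, then Lemma~\ref{lem:barrier} shows that $d_n$ never equals $w$ on that interval. By the intermediate value theorem, $d_n<w$ there as well. So induction gives
\begin{equation}\label{eq:stuck}
d_n(a_0)<w\qquad\hbox{for every}\ n\geq n_0.
\end{equation}

On the other hand, let $V_n^{a_0}$ be the level-$n$ vertex set of $y^{a_0}$. By~\eqref{eq:Nelson},
\[\P(e\in V_n\cap V_n^{a_0})\leq t_n^{2/(1+\exp(-a_0))}=o(t_n)\qquad\hbox{as}\ n\to\infty.\]
Every slot with its tail in $V_n\setminus V_n^{a_0}$ is changed, so $d_n(a_0)\geq1-o(1)$. This contradicts~\eqref{eq:stuck}.
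\end{proof}

\begin{proof}[Proof of Theorem A]
The system $\bfY$ factors onto the nontrivial iid process $1_{V_{n_0}}$, so it is essentially free. By Proposition~\ref{prop:factor} it is a factor of $\bfB$. Bowen has proved that all nontrivial Bernoulli shifts over a non-amenable group factor onto one another~\cite{Bow19}, so part (i) follows.

Almost surely only finitely many entries of $y_e$ differ from $\bot$. Thus $y_e$ defines a countable generating partition. Its Shannon entropy is at most
\[\mathrm{H}\big(\max\{\ell_e,n_0-1\}\big)+\sum_{n\geq n_0}4^{-n}k\big(\log(|D_n|+1)+2^n\log2\big).\]
This tends to $0$ as $n_0\to\infty$, so part (ii) holds if $n_0$ is chosen large enough.

Finally, suppose that $\bfY\times\bfZ$ is isomorphic to a Bernoulli shift $\bfK$. Then $\bfZ\times\bfB$ is a factor of $\bfK\times\bfB$, and hence of $\bfB$. This gives a factor map
\[\bfY\times\bfB\longrightarrow\bfY\times\bfZ\times\bfB\cong\bfK\times\bfB\]
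which is the identity on $\bfY$. Any invariant random set on the target pulls back to one on $\bfY\times\bfB$. By Proposition~\ref{prop:own}, the realization of $\bfY$ on $\bfK$ is therefore expanding on $\bfK\times\bfB$. This contradicts Proposition~\ref{prop:rigid}, and proves part (iii).
\end{proof}

\begin{rmk}
The last argument shows that $\bfY$ is not even a retract of a Bernoulli shift, in the following sense. If $\pi:\bfK\to\bfY$ is any factor map from a Bernoulli shift, then there is no factor map $\psi:\bfY\times\bfB\to\bfK$ for which $\pi\circ\psi$ is the first coordinate projection.
\end{rmk}

\section{Model spaces and Theorem B}

Now let $\Sigma=(\s_i:G\to\mathrm{Sym}(W_i))_{i\geq1}$ be a sofic approximation. We may assume that $\s_i^e$ is the identity, since this changes it on a vanishing fraction of $W_i$. For a compact metric space $K$, a \textbf{model} $x\in K^{W_i}$ has pullback names and an empirical distribution
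\[\Pi_v(x):=(x_{\s_i^g(v)})_{g\in G},\qquad P_x:=\frac{1}{|W_i|}\sum_{v\in W_i}\delta_{\Pi_v(x)}.\]
Let $\pi:(K^G,\mu,S)\to\bfY$ be a factor map, and let $\mu_\pi$ be the law of $(x,\pi(x))$ when $x$ has law $\mu$. Following~\cite[Section 3]{Aus}, $\pi$ is \textbf{model-surjective rel $\Sigma$} if, whenever models $y_i\in\Y^{W_i}$ satisfy $P_{y_i}\to\nu$ along a subsequence, there are $x_i\in K^{W_i}$ with $P_{(x_i,y_i)}\to\mu_\pi$ along that subsequence. All these limits are weak$^\ast$. It is shown there that this property does not depend on the choice of compact alphabets.

We use the standard law of large numbers for models, which follows from a second-moment estimate. If $P_{x_i}\to\mu$ and $b_i$ is a random labeling of $W_i$ by iid variables of law $\kappa$, then $P_{(x_i,b_i)}\to\mu\times\kappa^{\times G}$ in probability. Similarly, if a measurable function of finitely many coordinates is applied to the pullback names of $b_i$, then the empirical distribution of the result converges in probability to the law of the corresponding process.

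A model $y_i\in\Y^{W_i}$ determines a set $W_{i,n}$ of points whose level-$n$ entry is not $\bot$, and pointers $p_n(v,j)$ for $v\in W_{i,n}$.

\begin{lem}\label{lem:models}
There are models $y_i\in\Y^{W_i}$ with $P_{y_i}\to\nu$ and with the following property. For each $n>n_0$ and all sufficiently large $i$, every $f:W_i\to[0,1]$ which vanishes off $W_{i,n}$ satisfies
\begin{multline}\label{eq:cut}
\frac1k\sum_{(v,j):\ p_n(v,j)\neq\ast}f(v)f\big(\s_i^{p_n(v,j)}(v)\big)\\
\leq\frac{1}{t_n}\sum_s\eta_n(s)\sum_vf(v)f(\s_i^s(v))+\frac{|W_{i,n}|}{r}.
\end{multline}
\end{lem}

\begin{proof}
Fix $N$. Take the finite-range map which produces $\nu_N$ by the standard sampling, and apply it to the pullback names of iid labels on $W_i$. The empirical distribution of the resulting random model tends to $\nu_N$ in probability.

Let $n_0<n\leq N$, and condition on the labels $(\ell_v)_{v\in W_i}$. The $k|W_{i,n}|$ pointers at level $n$ are then independent, and each equals $s$ with probability at most $\eta_n(s)/t_n$. Given $A,A'\subseteq W_{i,n}$, consider the number of slots $(v,j)$ with $v\in A$ and $\s_i^{p_n(v,j)}(v)\in A'$. Its mean is at most
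\[\frac{k}{t_n}\sum_s\eta_n(s)\,\big|\{v\in A:\ \s_i^s(v)\in A'\}\big|.\]
By Hoeffding's inequality, it exceeds its mean by more than $r|W_{i,n}|=k^{1/2}|W_{i,n}|$ with probability at most $\exp(-2|W_{i,n}|)$. There are $4^{|W_{i,n}|}$ pairs $(A,A')$, and $|W_{i,n}|\to\infty$ in probability. So, with probability tending to $1$, no pair has such an excess. Taking $A=\{f>a\}$ and $A'=\{f>a'\}$ and integrating over $a,a'\in[0,1]$ gives~\eqref{eq:cut}.

Since $\nu_N\to\nu$, the lemma follows on letting $N$ tend to infinity sufficiently slowly with $i$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\bfK=(K^G,\kappa^{\times G},S)$ with $K$ compact, and suppose that $\pi:\bfK\to\bfY$ is model-surjective rel $\Sigma$. Lift the models $y_i$ from Lemma~\ref{lem:models} to models $x_i$. By the law of large numbers, there are also $b_i\in[0,1]^{W_i}$ such that
\[P_{(x_i,y_i,b_i)}\to\mu_\pi\times\mathrm{Leb}^{\times G}.\]
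The limit measure defines a copy of $\bfK\times\bfB$, on which the middle coordinate is the realization $\pi$.

Fix $n>n_0$. Let $f_e:(K\times\Y\times[0,1])^G\to[0,1]$ be continuous, depend on finitely many sites, and vanish when $y_{n,e}=\bot$. Apply~\eqref{eq:cut} to the function $v\mapsto f_e(\Pi_v(x_i,y_i,b_i))$. For each $s\in D_n$, the names $\Pi_{\s_i^s(v)}$ and $S^s\Pi_v$ agree on the relevant sites for all but $o(|W_i|)$ points $v$. Dividing by $|W_i|$ and letting $i\to\infty$, we obtain
\[\frac1k\sum_{j=1}^k\E f_ef_{p_n(e,j)}\leq\frac{1}{t_n}\sum_s\eta_n(s)\,\E f_ef_s+\frac{t_n}{r},\]
where $f_\ast:=0$ as before. By approximation in $L^2$, this also holds when $f$ is the indicator of any invariant random set $U\subseteq V_n$ on $\bfK\times\bfB$.

Let $U$ have density $\tau t_n$. Since $\bfK\times\bfB$ is Bernoulli, we may apply~\eqref{eq:mixing}. Together with Lemma~\ref{lem:dangling} and~\eqref{eq:c4}, it gives
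\[q_n(U)\leq\tau^2t_n+\rho_n/t_n+t_n/r+3\rho_n/t_n^2\leq(\tau^2+\eps)t_n.\]
Thus $\pi$ is expanding on $\bfK\times\bfB$, contrary to Proposition~\ref{prop:rigid}.
\end{proof}

\begin{proof}[Proof of Corollary A$''$]
The system $\bfY$ is ergodic and non-atomic. By Seward's generator theorem~\cite[Theorem 1.1]{Sew}, if such a system has a generating partition of entropy less than $\mathrm{H}(p,1-p)$, then it has a two-set generating partition with distribution $(p,1-p)$. Part (i) follows by taking $\delta=\mathrm{H}(p,1-p)$ in Theorem A.

For part (ii), let $h\in(0,\infty)$ and take $\delta=h$. The sofic entropy $\mathrm{h}_\Sigma(\bfY)$ is non-negative because $\bfY$ has good models over $\Sigma$, by Lemma~\ref{lem:models}. It is less than $h$ because it is bounded by the entropy of any generating partition~\cite{Bowen10}. Let $\bfK$ be a Bernoulli shift with base entropy $h-\mathrm{h}_\Sigma(\bfY)$. Taking a product with a Bernoulli shift adds its base entropy to the sofic entropy~\cite{Bowen10}, so $\mathrm{h}_\Sigma(\bfY\times\bfK)=h$. This product is a factor of $\bfB$, and by part (iii) of Theorem A it is not a complemented factor of a Bernoulli shift.
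\end{proof}

\end{document}
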